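\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Hdg}[2]{\mathcal{H}^{#1,#2}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\wS}{\widetilde{S}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Rational Curves of Higher Degree on Cubic Threefolds]{Abel-Jacobi Maps and Rational Curves of Higher Degree on Smooth Cubic Threefolds}
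\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Hdg{d}{0}(X)$ be the space of smooth rational curves of degree $d$ on a smooth cubic threefold $X$. Harris, Roth and Starr proved that for $d\le 5$ its Abel-Jacobi map is its maximal rationally connected fibration, and offered this as a first case of a general hypothesis. We disprove the hypothesis: for every smooth $X$ and every $d\ge 32$, the space $\Hdg{d}{0}(X)$ is of general type. In the other direction, we extend their theorem to $d=7$ for every smooth $X$, and to $d=6$ for general $X$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The effective divisors of large degree on a curve form a projective bundle over its Jacobian. The Jacobian can therefore be defined as the base of the maximal rationally connected (mrc) fibration of a space of cycles. Harris, Roth and Starr \cite{HRS} proposed that the intermediate Jacobian of a rationally connected threefold should arise in the same way from spaces of curves, and above all of rational curves. Their test case was a smooth cubic threefold $X\subset\PP^4$. They proved that the Abel-Jacobi map
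$$u_{d,g}:\Hdg{d}{g}(X)\to J(X)$$
on the space of curves of degree $d$ and genus $g$ is the mrc fibration when $d\le 5$; see also \cite{MT,IM}. They also showed that $u_{d,0}$ is dominant, with irreducible general fiber, for all $d\ge4$.

Later results have supported this picture. For an intersection of two quadrics in $\PP^5$, Castravet \cite{Ca} verified it for rational curves of arbitrarily large degree. Voisin \cite{Vo} verified it for elliptic sextics on a general cubic. Li, Lin, Pertusi and Zhao \cite{LLPZ} proved an analogue for moduli of stable objects of primitive class in the Kuznetsov component of any smooth cubic, with no upper bound on the dimension. One might expect, then, that $u_{d,0}$ is the mrc fibration for every $d$. We will see that the pattern continues a little further and then breaks down completely.

\begin{thm}\label{mainthm}
Let $X\subset\PP^4$ be a smooth cubic threefold.
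\begin{enumerate}
\item If $d\ge 32$, or if $d\in\{24,28,30\}$, then $\Hdg{d}{0}(X)$ is of general type. In particular it is its own mrc quotient, and the general fiber of $u_{d,0}$ is a variety of general type of dimension $2d-5$.
\item The map $u_{7,0}$ is the mrc fibration of $\Hdg{7}{0}(X)$. Its general fiber is birational to a smooth Fano variety of dimension $9$.
\item If $X$ is general, then $u_{6,0}$ is the mrc fibration of $\Hdg{6}{0}(X)$.
\end{enumerate}
\end{thm}

Parts (1) and (2) require no genericity of $X$. The theorem does not locate the exact point of transition. The degrees $8\le d\le 31$ other than $24,28,30$ remain open, as does $d=6$ on special cubics. Remark~\ref{rem-eight} gives a heuristic reason to think that $7$ is the last degree in which the fibers are rationally connected.

The closest earlier work on part (1) concerns hypersurfaces of higher dimension. Starr \cite{St} showed that the Kontsevich stack of a general hypersurface has canonical singularities when the ambient dimension is at least the sum of the degrees of the hypersurface and the curves, and that its canonical class is often big. De Jong and Starr \cite{dJS2} computed the virtual canonical class in general, and in \cite{dJS1} they constructed $2$-forms in the case of cubic fourfolds. Beheshti and Starr \cite{BS}, Beheshti \cite{Be}, and Beheshti and Riedl \cite{BR} proved non-uniruledness results by studying the normal sheaf of a ruled surface swept out by rational curves. We take over that point of view.

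For a cubic threefold the Kontsevich space has a second component, made of multiple covers of lines (see \cite{CS}), and we have no control over its singularities. Our method avoids them. On an arbitrary birational model, we express the canonical degree of a general curve in terms of a subsheaf of $T_X$ on the associated ruled surface. We then estimate this subsheaf twice by inequalities of Bogomolov type, once directly and once through the surjection $\Omega^2_{\PP^4}(2)|_X\to T_X$. An unknown divisor, which records the singularities, enters the two estimates with opposite signs, so it can be eliminated.

Part (3) follows from Voisin's theorem by residuation in a scroll, as in \cite{HRS}. For part (2) we identify $\Hdg{7}{0}(X)$ birationally with one of the moduli spaces of \cite{LLPZ}. The strategy of doing so is suggested there, using twisted ideal sheaves; we use a line bundle of degree $3$ on the curve.

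\subsection{Notation}
We work over $\mathbb{C}$. The space $\Hdg{d}{g}(X)$ parametrizes smooth connected curves. Birational properties of a variety refer to a smooth projective model. We put
$$\cM=\Omega_{\PP^4}(1)|_X=\ker\bigl(\OO_X^{\oplus5}\to\OO_X(1)\bigr).$$
A bundle on $\PP^1$ is \emph{balanced} if the degrees of its summands differ by at most one.

\section{Review of Rational Curves on a Cubic Threefold}

The space $\Hdg{d}{0}(X)$ is irreducible of dimension $2d$, and its general member is free \cite{HRS,CS}. A general quartic spans $\PP^4$ \cite[\S6]{HRS}. A tree of free curves, at least one of which is very free, deforms to an embedded very free rational curve \cite[II.3, II.7]{Ko}. We will often use these facts to check an open condition on a tree.

Let $a\in X$ be general. As $\ell$ varies over the lines in $X$, the conics $q$ residual to $\ell$ in the planes $\langle a,\ell\rangle$ sweep out $X$. So a general such conic is very free, and
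$$T_X|_q=T_q\oplus\OO_{\PP^1}(1)^{\oplus2}.$$
In particular, it has a general tangent direction at $a$, and away from $a$ it misses any given curve.

\begin{lem}\label{lem-bal}
For $d\ge4$ and general $C\in\Hdg{d}{0}(X)$, the bundles $\cM|_C$ and $T_X|_C$ are balanced.
\end{lem}

\begin{proof}
On a rational normal curve of degree $j\le4$ we have $\cM=\OO(-1)^{\oplus j}\oplus\OO^{\oplus4-j}$. Attaching a rational normal quartic and smoothing therefore preserves the balancedness of $\cM$. This proves the first assertion by induction.

For the second, attach a general conic $q$ at a general point $a$ of a general curve $C'$. Let $\cV\subset T_X|_{C'}$ consist of the sections whose value at $a$ is tangent to $q$. If a line bundle $A$ on $C'\cup q$ has degree $-2$ on $q$, then $T_X\otimes A$ restricts to $\OO\oplus\OO(-1)^{\oplus2}$ on $q$. Hence it has the same cohomology as $\cV\otimes A|_{C'}$. By semicontinuity, $T_X$ is at least as balanced on a smoothing as the twist of $\cV$ by $\OO_{\PP^1}(2)$.

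Since $T_aq$ is general, the splitting type of this twist is obtained from that of $T_X|_{C'}$ by adding $1$ to every entry and a further $1$ to a smallest entry. This operation preserves balancedness. For $d$ even we start from a conic. For $d$ odd we start from a line, and the first two steps are $(2,0,0)\mapsto(3,2,1)\mapsto(4,3,3)$.
\end{proof}

\section{Sextic Rational Curves}

In this section $X$ is general. Let $\Hdg{6}{1}_\circ(X)$ parametrize the elliptic sextics in $X$ that span $\PP^4$. We use the following result.

\begin{thm}[{\cite[Theorem 2.1 and its proof]{Vo}}]\label{thm-vo}
The space $\Hdg{6}{1}_\circ(X)$ is irreducible of dimension $12$, and its Abel-Jacobi map is dominant with rationally connected general fiber.
\end{thm}

A nondegenerate elliptic sextic $E\subset\PP^4$ is $3$-regular \cite[Theorem 3.1]{GLP}. So the pairs $(E,X)$ form an irreducible family, and we may treat $E$ as a general elliptic sextic and $X$ as a general cubic containing it. Let $I$ be the $13$-dimensional variety of pairs $(E,\eta)$ with $E\subset X$ and $\eta\in\operatorname{Pic}^2(E)$.

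\begin{lem}\label{lem-res}
There is a dominant rational map $I\dashrightarrow\Hdg{6}{0}(X)$ which commutes with the Abel-Jacobi maps up to sign and translation.
\end{lem}

\begin{proof}
The curve $E$ is a general projection of an elliptic normal curve in $\PP^5$. The lines spanned by the divisors in $|\eta|$ sweep out a quartic scroll $\Sigma\cong\PP^1\times\PP^1$ in $\PP^5$. Its hyperplane class is $D+2F$, where $F$ is a ruling and $D^2=0$, and $E\sim2D+2F$. The projection $\nu:\Sigma\to\PP^4$ is an embedding away from finitely many points, none of them on $E$.

Since $E$ is cut out by cubics, the curves residual to $E$ in cubic sections form a basepoint free subsystem of $|D+4F|$. So $\nu^*X=E+C$, where $C$ is a smooth rational sextic embedded by $\nu$. The class of $E+C$ in $CH_1(X)$ is constant.

The map $\nu$ is given by a surjection $\OO^{\oplus5}\to\OO(2)^{\oplus2}$ on $\PP^1$. Its kernel has rank $3$, degree $-4$ and no sections, so it is $\OO(-1)^{\oplus2}\oplus\OO(-2)$. The bundle $\cM|_C$ is an extension of $\OO(-2)$ by this kernel, and so equals $\OO(-1)^{\oplus2}\oplus\OO(-2)^{\oplus2}$. Its subbundles of type $(-1,-1,-2)$ form a $\PP^1$, and such a subbundle determines $(E,\eta)$. Thus $(E,\eta)\mapsto C$ has fibers of dimension at most one, and is dominant.
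\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}(3)]
The universal curve $\cU\to\Hdg{6}{1}_\circ(X)$ dominates $I$ by $(E,a)\mapsto(E,2a)$. By Lemma~\ref{lem-res} and Theorem~\ref{thm-vo}, it suffices to show that the mrc fibration of $\cU$ contracts a very general fiber $E$.

Serre's construction gives a rank two bundle $\cF$ on $X$ and a sequence
$$0\to\OO_X\xrightarrow{s_E}\cF\to I_E(2)\to0.$$
Two of the quadrics containing $E$ have independent differentials at a general point of $E$. Indeed, $h^0(I_E(2))$ is constant by regularity, and the assertion holds for the sextics on a smooth quartic del Pezzo surface given by plane cubics through three of the five points. The differential of a general cubic containing $E$ is not in the span of these two. So the quadrics generate $I_E(2)$ on $X$ at a general point of $E$, and $\cF$ is globally generated on an open set $X^\circ$ meeting $E$.

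The variety $\{(s,a)\in\PP H^0(\cF)\times X^\circ: s(a)=0\}$ is a projective bundle over $X^\circ$, hence rationally connected. It maps rationally to $\cU$, and its image contains a dense subset of the fiber $E$. So that fiber is contracted.
\end{proof}

\section{Septic Rational Curves}

Now $X$ is again any smooth cubic. Its Kuznetsov component $\Ku(X)$ consists of the complexes $\cE$ with $H^*(\cE)=H^*(\cE(-1))=0$. We equip it with the stability condition $\sigma=\sigma(\alpha,-\frac12)$, $0<\alpha<\frac12$, of \cite{BLMS}, in the notation of \cite[\S3]{PY}.

\begin{thm}[{\cite[Theorem 1.4]{LLPZ}}]\label{thm-llpz}
For a primitive numerical class $v$ of $\Ku(X)$, the moduli space $M_\sigma(v)$ is smooth, irreducible and projective of dimension $1-\chi(v,v)$. If this dimension exceeds $5$, the map $M_\sigma(v)\to J(X)$ given by $c_2$ is surjective, and its general fiber is a smooth connected Fano variety.
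\end{thm}

\subsection{A bundle attached to a curve}
Let $C\subset X$ be a nodal curve whose connected components have genus $0$. Let $A$ be a globally generated line bundle on $C$ with $H^0(A(-1))=0$, the twist being by $\OO_X(-1)$. Put $\cK(A)=\ker(H^0(A)\otimes\OO_X\to A)$. By Serre duality,
$$\Ext^1(\cK(A),\OO_X(-1))=H^1(A(-1))^*.$$
The universal extension gives a torsion-free sheaf $\cE(A)$ and an exact sequence
\begin{equation}\label{eq-res}
0\to H^1(A(-1))\otimes\OO_X(-1)\to\cE(A)\to H^0(A)\otimes\OO_X\to A\to0.
\end{equation}
The sheaf $\cE(A)$ lies in $\Ku(X)$; up to shift, it is the projection of $A$ to that category. The construction works in families, and it is an exact functor of $A$.

Put $A^\dagger=\mathcal{E}xt^2(A,\OO_X(-1))=A^{-1}\otimes\omega_C(1)$. Dualizing \eqref{eq-res} shows that $\cE(A)$ is locally free when $A^\dagger$ is globally generated. In that case $\cE(A)^\vee(-1)=\cE(A^\dagger)$.

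For a line $\ell$ we get $\cE(\OO_\ell)=I_\ell$. For a conic $q$ we get a rank two bundle $\cE_q=\cE(\OO_q)$ of slope $-\frac12$ with $c_2=[q]$. It has no sections, so it is slope stable.

For a smooth rational septic $C$, take $A=\OO_{\PP^1}(3)$, so that $A^\dagger=\OO_{\PP^1}(2)$. Write $\cE_C=\cE(A)$. This is a vector bundle with
$$\ch_{\le2}(\cE_C)=7-3h-\tfrac56h^2,$$
where $h$ is the hyperplane class. Its class $v$ is primitive, and Riemann--Roch gives $\chi(v,v)=-13$. Moreover $c_2(\cE_C)-[C]\in CH^2(X)$ is independent of $C$.

\begin{lem}\label{lem-stab}
For general $C$, the bundle $\cE_C$ is $\sigma$-stable.
\end{lem}

\begin{proof}
We first show that every nonzero torsion-free quotient of $\cE_C$ has slope greater than $-\frac12$. This is an open condition. We check it on $C_0=\ell\cup q_1\cup q_2\cup q_3$, where the $q_i$ are general conics through three general points of a general line $\ell$. The conics have distinct residual lines, hence distinct Abel-Jacobi images. So the bundles $\cE_{q_i}$ are pairwise nonisomorphic.

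Give $A$ degree $0$ on $\ell$ and degree $1$ on each $q_i$. Then we have an exact sequence
$$0\to\textstyle\bigoplus_i\cE_{q_i}\to\cE(A)\to I_\ell\to0.$$
Its pushout to $\cE_{q_i}$ is $\cE(A|_{\ell\cup q_i})$. This is locally free, because $(A|_{\ell\cup q_i})^\dagger$ is trivial. Since $I_\ell$ is not locally free, the pushout does not split.

Suppose $\cE(A)$ has a nonzero map to a slope stable reflexive sheaf $\cF$ of slope at most $-\frac12$. As $\Hom(I_\ell,\cF)=0$, the map is nonzero on some $\cE_{q_i}$. It is then an isomorphism on that summand and zero on the other two. This splits the $i$th pushout, a contradiction.

Thus $\cE_C$ lies in the tilted heart $\operatorname{Coh}^{-1/2}(X)$ for general $C$. Its twisted first Chern character is $-3h+\frac72h=\frac12h$, the least positive value. An object of this heart with twisted first Chern character zero has no nonzero map to a torsion-free sheaf. Hence $\cE_C$ is tilt stable.

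The rest is as for ideal sheaves of lines in \cite{PY}. The second tilt preserves semistability except for subobjects supported at points \cite[proof of Proposition 2.15]{BLMS}, and there are none because $\cE_C$ is locally free. An object of $\Ku(X)$ that is semistable after the second tilt is $\sigma$-semistable \cite[\S3]{PY}. Finally, $\cE_C$ is stable because $v$ is primitive.
\end{proof}

\subsection{Recovering the curve}

\begin{lem}\label{lem-quad}
A general rational septic in $X$ lies on no quadric.
\end{lem}

\begin{proof}
Let $\Pi$ be a general hyperplane and $C_4\subset X\cap\Pi$ a general smooth rational quartic. It is very free in $X$, and it lies on a unique quadric $Q\subset\Pi$. Attach a line $m\not\subset\Pi$ at a general point of $C_4$, and a general conic $q$ at another general point $a$.

The plane of $q$ misses $m$, since the general line residual to $q$ misses the plane $\langle a,m\rangle$. The second point of $q\cap\Pi$ is a general point of $X\cap\Pi$, so it is not on $Q$. A quadric containing $C_4\cup m\cup q$ therefore contains $\Pi$. The residual hyperplane would contain $m\cup q$, which spans $\PP^4$. So there is no such quadric, and the same holds for a smoothing.
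\end{proof}

\begin{prop}\label{prop-rec}
If $C$ lies on no quadric, then $\cE=\cE_C$ determines $C$. More precisely, $C$ is the set of points at which the cokernel of some nonzero skew-symmetric map $\cE^\vee(-1)\to\cE$ fails to be locally free.
\end{prop}

\begin{proof}
Recall that $\cE^\vee(-1)=\cE(A^\dagger)$. Each $w\in\Hom(A^\dagger,A)=H^0(\OO_{\PP^1}(1))$ induces a map $\phi_w:\cE^\vee(-1)\to\cE$. If $w\neq0$ vanishes at $a\in C$, the snake lemma applied to \eqref{eq-res} shows that the cokernel of $\phi_w$ is the ideal sheaf of $a$. So it suffices to show that the skew maps are exactly the $\phi_w$.

Given any $\phi:\cE^\vee(-1)\to\cE$, let $l(\phi)$ be the $4\times4$ matrix of linear forms
$$H^0(A)^*\otimes\OO_X(-1)\to\cE^\vee(-1)\xrightarrow{\phi}\cE\to H^0(A)\otimes\OO_X.$$
Clearly $l(\phi_w)=0$. Conversely, if $l(\phi)=0$, then $\phi$ induces a map $\cK(A^\dagger)\to\cK(A)$. Passing to double duals, we obtain a map $w:A^\dagger\to A$. The difference $\phi-\phi_w$ takes values in $\OO_X(-1)^{\oplus3}$, and so vanishes because $H^0(\cE)=0$.

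In particular $\phi_w+\phi_w^t=\phi_{w'}$ for some $w'$. At a point $a\in C$, the map $\phi_w$ induces
$$\Tor_1(A^\dagger,\mathbb{C}_a)\to\Tor_1(A,\mathbb{C}_a).$$
These spaces are dual up to a twist. The resulting bilinear form is a multiple of the wedge product on the conormal space of $C$, as one sees from the Koszul resolution. It is therefore alternating, and $w'(a)=0$. As $a$ is arbitrary, $\phi_w$ is skew.

Finally, suppose that $\phi$ is skew and $l=l(\phi)\ne0$. Regard $l$ as a linear form on $\PP^4$ with values in $\wedge^2H^0(A)$. At each $a\in C$, the contraction of $l(a)$ with evaluation at $a$ is zero. So the Pfaffian of $l$ is a quadric containing $C$, and hence vanishes identically. The values of $l$ then form a linear space of decomposable bivectors. Such a space lies in $e\wedge H^0(A)$ for some vector $e$, or in $\wedge^2U$ for some $3$-dimensional $U\subset H^0(A)$.

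In the first case, the contraction condition forces $l(a)=0$ wherever $e(a)\neq0$. Then $C$ lies in a hyperplane, a contradiction.

In the second case, the three entries of $l$ restrict on $C$ to $gu_1,gu_2,gu_3$, where $u_1,u_2,u_3$ is a basis of $U$ and $g$ is a nonzero rational section of $\OO_{\PP^1}(4)$. If the $u_i$ have a common zero, they satisfy a quadratic relation, and $C$ lies on a quadric. If not, $g$ is regular and $C$ has a $4$-secant line. Then $H^0(\OO_{\PP^4}(2))\to H^0(\OO_C(2))$ is not surjective. Both spaces have dimension $15$, so again $C$ lies on a quadric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}(2)]
By Lemmas~\ref{lem-stab} and \ref{lem-quad} and Proposition~\ref{prop-rec}, the assignment $C\mapsto\cE_C$ is a generically injective rational map $\Hdg{7}{0}(X)\dashrightarrow M_\sigma(v)$. Both varieties are irreducible of dimension $14$, so the map is birational. It commutes with the maps to $J(X)$ up to translation. Theorem~\ref{thm-llpz} now applies, and smooth Fano varieties are rationally connected.
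\end{proof}

\section{Ruled Surfaces and a Bogomolov Inequality}\label{sec-ruled}

Let $d\geq 4$. Let $B$ be a smooth projective curve with a rational map to $\Hdg{d}{0}(X)$, and assume that its general point corresponds to a curve $C$ as in Lemma~\ref{lem-bal}. By Tsen's theorem, the family of curves is birational to a $\PP^1$-bundle $P\to B$ with a rational map $f:P\dashrightarrow X$. The map is defined by a linear system in $|L_P|$ without fixed components.

Choose $P$ so that $L_P^2$ is minimal. An elementary transformation at a base point of multiplicity $k$ changes $L_P^2$ by $d(d-2k)$. So all base points, including the infinitely near ones, have multiplicity at most $d/2$.

Let $\wS$ be the blow-up of all the base points, and put $H=f^*\OO_X(1)$ on $\wS$. Let $\pi:S\to B$ be an intermediate blow-up, of $\delta$ points with multiplicities $k_1,\dots,k_\delta$. Write $E_i$ for the total transforms of the exceptional curves, and $\omega$ for the relative canonical class. The class $L=L_P-\sum k_iE_i$ is nef. Put
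$$x=L^2,\qquad y=\sum_i k_i\Bigl(1-\frac{k_i}{d}\Bigr).$$
On $P$ we have $L_P\cdot\omega_{P/B}=-L_P^2/d$, and therefore
\begin{equation}\label{eq-Lw}
L\cdot\omega=y-x/d.
\end{equation}
For a coherent sheaf $\cF$ on $S$, Riemann--Roch gives
\begin{equation}\label{eq-grr}
\lambda(\cF):=\deg\pi_*\cF-\deg R^1\pi_*\cF=\ch_2(\cF)-\tfrac12c_1(\cF)\cdot\omega.
\end{equation}
Here the degree of a torsion sheaf is its length.

We will use three bundles $\cV$ on $X$, with the following ranks $r$, slopes $\mu$ and constants $e$.
$$
\begin{array}{c|c|c|c|l}
\cV&r&\mu&\ch_2&\quad e\\ \hline
T_X&3&2/3&-2h^2&0,\ \frac53,\ \frac43\quad\text{for }d\equiv0,1,2\pmod 3\\[3pt]
\wedge^2\cM&6&-1/2&-\frac12h^2&0,\ \frac32,\ 1,\ \frac32\quad\text{for }d\equiv0,1,2,3\pmod4\\[3pt]
\cM&4&-1/4&-\frac12h^2&0,\ \frac34,\ \frac12,\ \frac14\quad\text{for }d\equiv0,1,2,3\pmod4
\end{array}
$$
Let $n-1$ be the least degree of a summand of $\cV|_C$, and let $\rho=h^0(\cV|_C\otimes\OO_{\PP^1}(-n))$. Put
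$$p=\frac nd=\mu+\frac{\tau}{d},\qquad\text{where }\tau=1-\frac\rho r.$$
By Lemma~\ref{lem-bal}, $\cV|_C\otimes\OO_{\PP^1}(-n)=\OO^{\oplus\rho}\oplus\OO(-1)^{\oplus r-\rho}$, with one exception. For $\cV=\wedge^2\cM$ and $d\equiv2\pmod4$, it is $\OO(1)\oplus\OO^{\oplus4}\oplus\OO(-1)$. Put $\zeta=1$ in the exceptional case and $\zeta=0$ otherwise. In all cases $0\le\tau\le1$. Finally, with braces denoting fractional parts, let
$$v_i=\{pk_i\}(1-\{pk_i\})\le\tfrac14.$$

\begin{prop}\label{prop-bog}
Let $\cF$ be a torsion-free sheaf on $S$. Suppose that away from finitely many points it is a subsheaf of $f^*\cV$, equal to $f^*\cV$ along a general fiber. Write $c_1(\cF)=r\mu L-W$, with $W$ effective and supported in fibers. Then
$$\lambda(\cF)\le\Bigl(\frac{r\mu^2}{2}+\frac{r\mu+e}{2d}\Bigr)x-\Bigl(\frac{rp}2-\frac{\zeta}{d}\Bigr)y-p\,L\cdot W+\frac r2\sum_iv_i.$$
\end{prop}

\begin{proof}
We begin with an observation. Suppose that a line bundle $N$ of fiber degree $j$ has sections with no common zero on a general fiber. Then
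\begin{equation}\label{eq-hodge}
N\cdot L\ge jx/2d.
\end{equation}
Indeed, we may replace $N$ by its moving part, so that $N^2\ge0$. The class $dN-jL$ has fiber degree zero, so $(dN-jL)^2\le0$. This gives \eqref{eq-hodge} for $j>0$, and the case $j=0$ is clear.

Let $A$ be a divisor of fiber degree $n$, and put $\cU=\pi_*\cF(-A)$, a bundle of rank $\rho$. Since $R^1\pi_*\cF(-A)$ is torsion, \eqref{eq-grr} gives
\begin{equation}\label{eq-twist}
\lambda(\cF)\le\deg\cU+c_1(\cF)\cdot A-\tfrac r2(A^2+A\cdot\omega).
\end{equation}

Suppose first that $\zeta=0$. Then $\wedge^\rho\cV$ is a subbundle of a sum of copies of $\OO_X(c)$, where $c=e+\rho\mu$. For $\cM$ and $\wedge^2\cM$ we have $c=0$, and this is clear. For $T_X$ we have $c=0,2,3$ when $\rho=0,1,2$. Here we use $\wedge^2T_X=\Omega_X(2)$, and the fact that $\Omega_X(2)$ and $T_X(1)=\Omega^2_X(3)$ are globally generated.

The map $\pi^*\cU\to\cF(-A)$ is the inclusion of a subbundle along a general fiber. So \eqref{eq-hodge} applies to $cL-\rho A-\pi^*c_1(\cU)$, which has fiber degree $ed-\rho\tau$. We get
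\begin{equation}\label{eq-U}
d\deg\cU\le cx-\rho A\cdot L-\frac{ed-\rho\tau}{2d}\,x.
\end{equation}

If $\zeta=1$, the map $\pi^*\cU\to\cF(-A)$ has an image $\mathcal I$ of rank $5$ and a kernel $\cK$ of rank $1$. Differentiation along the fibers maps $\cK$ to $\cF(-A+\omega)$. Along a general fiber, both $\mathcal I$ and $\cK$ are thereby subbundles. Since $\wedge^5(\wedge^2\cM)=(\wedge^2\cM)(-2)$, we may apply \eqref{eq-hodge} to
$$-2L-5A-c_1(\mathcal I)\qquad\text{and}\qquad\omega-A-c_1(\cK).$$
Their fiber degrees are $d/2$ and $d/2-2$. Adding the results and using \eqref{eq-Lw}, we obtain \eqref{eq-U} with $\rho=6$, $\tau=0$, $c=-2$, $e=1$, and with an extra term $y$ on the right.

Substitute \eqref{eq-U} in \eqref{eq-twist}. The resulting bound does not change when a multiple of a fiber is added to $A$, because $\rho=r(\mu d+1-n)$. Modulo rational multiples of a fiber,
$$A\equiv pL+\sum_i(pk_i-a_i)E_i,$$
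where the integers $a_i$ are at our disposal. Average over $a_i\in\{\lfloor pk_i\rfloor,\lfloor pk_i\rfloor+1\}$, with weights giving $a_i$ the mean $pk_i$. Its variance is then $v_i$. In terms linear in $A$, the averaging replaces $A$ by $pL$, and it replaces $A^2$ by $p^2x-\sum v_i$. Thus
$$\lambda(\cF)\le\frac{ed-\rho\tau}{2d^2}x+\frac{\zeta y}{d}+p(r\mu x-L\cdot W)-\frac r2\Bigl(p^2x+p\,L\cdot\omega-\sum_i v_i\Bigr).$$
Now use \eqref{eq-Lw}, $p=\mu+\tau/d$ and $\rho=r(1-\tau)$. The terms in $x/d^2$ cancel, and the stated inequality remains.
\end{proof}

\section{Rational Curves of Large Degree}

From now on $d\ge32$ or $d\in\{24,28,30\}$. Let $Y$ be any normal projective variety birational to $\Hdg{d}{0}(X)$. Let $B\subset Y$ be a general complete intersection of $2d-1$ members of a very ample linear system. Then $B$ lies in the smooth locus of $Y$, and Section~\ref{sec-ruled} applies to it. Our goal is the following estimate.

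\begin{prop}\label{prop-main}
We have $K_Y\cdot B\ge H^2/40d$.
\end{prop}

\subsection{The sheaf of deformations}
The curve $B$ is a general fiber of a smooth projective family $\mathcal B\to T$, with $T$ smooth, whose evaluation map $g:\mathcal B\to Y_{\rm reg}$ is smooth. Carry out the constructions of Section~\ref{sec-ruled} on the geometric generic fiber. After replacing $T$ by an \'etale cover of an open subset, we may assume that $P$, $f$ and the successive blow-ups vary in families over $T$, the centers of the blow-ups being sections.

Let $\Delta\subset B$ be the set of points lying under a base point of $f$. It extends to a divisor in $\mathcal B$, \'etale over $T$, which we also call $\Delta$. Put
$$\kappa=K_Y\cdot B+\#\Delta.$$

Let $S$ be any intermediate blow-up and $\mathcal S\to\mathcal B$ the corresponding family. The preimage of $\Delta$ in $\mathcal S$ is supported on a relative normal crossings divisor. Restricting logarithmic vector fields to $S$, we obtain an exact sequence of vector bundles
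$$0\to T_{\log}\to T_{\mathcal S}(-\log)|_S\to\pi^*\mathcal T\to0,\qquad\mathcal T=T_{\mathcal B}(-\log\Delta)|_B.$$
Define $\cG$ to be the image of the middle term, under $df$, in the sheaf of rational sections of $f^*T_X$. It is torsion-free. Where $f$ is defined, it is a subsheaf of $f^*T_X$, and along a general fiber $C$ the two are equal because $C$ is free. So
$$c_1(\cG)=2L-W$$
for an effective divisor $W$ supported in fibers. This is the unknown divisor mentioned in the introduction.

\begin{lem}\label{lem-kappa}
We have $\kappa\ge-\lambda(\cG)-\delta$.
\end{lem}

\begin{proof}
The line bundle $T_{\log}$ is the pullback of $T_{P/B}$, twisted by $-E_i$ for each center that is not a node of the reduced fiber. By \eqref{eq-grr}, each such center contributes $-1$ to $\lambda(T_{\log})$. So $\lambda(T_{\log})\ge-\delta$.

The sheaf $\mathcal N=\cG/T_{\log}$ is a quotient of $\pi^*\mathcal T$, so $R^1\pi_*\mathcal N=0$. At a general point of $B$, the map $\mathcal T\to\pi_*\mathcal N$ is the surjection $dg$ onto $T_Y=H^0(N_{C/X})$. Its image in $\pi_*\mathcal N/\text{torsion}$ therefore has full rank, and is isomorphic to $dg(\mathcal T)\subset T_Y|_B$. Since $g$ is smooth, this last subsheaf has colength at most $\#\Delta$. Hence $\lambda(\mathcal N)\ge-\kappa$, and the lemma follows by adding.
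\end{proof}

We now choose $S$. For $b\in\Delta$, let $\beta_b$ be the sum of $k-1$ over all base points above $b$, where $k$ is the multiplicity. Say that $b$ is \emph{mild} if $\beta_b\le1$ and the strict transform of the fiber $P_b$ is not a component of $W$. This does not depend on the blow-up used to define $W$.

Over the mild points we blow up nothing. Over the other points of $\Delta$ we blow up exactly the base points of multiplicity at least $2$. This is possible because multiplicities do not increase on passing to infinitely near points. The base points left on $S$, including infinitely near ones, have multiplicity $1$ or $2$. Let $m_1$ and $m_2$ be their respective numbers, and let $\gamma$ be the length of $\cG^{\vee\vee}/\cG$.

\begin{lem}\label{lem-mild}
If $b$ is mild and $z\in P_b$ is a base point of multiplicity $k$, then $\cG^{\vee\vee}/\cG$ has length at least $2k$ at $z$.
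\end{lem}

\begin{proof}
Choose local coordinates $(s,t,w_1,w_2,\dots)$ on $\mathcal S$ at $z$. Here the $w_j$ come from $T$, the function $t$ defines $\Delta$ in $\mathcal B$, and $s$ is a fiber coordinate. Near $z$, the sheaf $\cG$ is generated by the images of $\partial_s$, $t\partial_t$ and the $\partial_{w_j}$. Since $b$ is mild, the bundle $\cG^{\vee\vee}$ has determinant $\OO(2L)$ near $P_b$. The Fitting ideal of $\cG^{\vee\vee}/\cG$ is generated by the determinants of triples of generators, viewed as sections of $\OO(2L)$.

Since $B$ is general, the restriction of $f$ to the divisor $t=0$ extends to a morphism $f_0$ near $P_b$. On $P_b$ the field $t\partial_t$ gives zero, and the other fields give regular sections of $f_0^*T_X$. So the determinants restrict to regular sections of $f_0^*\OO_X(2)$.

On the other hand, $\OO(L)|_{P_b}=f_0^*\OO_X(1)\otimes\OO(Z)$, where the base divisor $Z$ contains $z$ with multiplicity at least $k$. As sections of $\OO(2L)|_{P_b}$, the determinants thus vanish to order at least $2k$ at $z$. So the restriction of $\cG^{\vee\vee}/\cG$ to $P_b$ already has length at least $2k$ there.
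\end{proof}

\subsection{Three inequalities}
We attach subscripts $1,2,3$ to the constants $e,p,\tau,v_i$ of the bundles $T_X$, $\wedge^2\cM$, $\cM$ respectively. The symbol $\zeta$ refers to $\wedge^2\cM$.

First, $\lambda(\cG)=\lambda(\cG^{\vee\vee})-\gamma$. Lemma~\ref{lem-kappa} and Proposition~\ref{prop-bog}, applied to $\cG^{\vee\vee}$, give
\begin{equation}\label{eq-1}
\kappa\ge\gamma-\delta-\Bigl(\frac23+\frac{2+e_1}{2d}\Bigr)x+\frac32p_1y+p_1L\cdot W-\frac32\sum_i v_{1,i}.
\end{equation}

Next we work on $\wS$, which is a blow-up of $P$ in $\delta+m_1+m_2$ points. Writing $\widetilde\omega$ for its relative canonical class, we have
\begin{equation}\label{eq-H}
H^2=x-m_1-4m_2,\qquad H\cdot\widetilde\omega=y-x/d+m_1+2m_2.
\end{equation}
Let $\widetilde{\cG}\subset f^*T_X$ be the sheaf of deformations on $\wS$. There is a surjection
$$\wedge^2\cM=\Omega^2_{\PP^4}(2)|_X\to\Omega^2_X(2)=T_X.$$
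Let $\widetilde{\cF}\subset f^*\!\wedge^2\!\cM$ be the preimage of $\widetilde{\cG}$. By \eqref{eq-grr},
$$\lambda(\widetilde{\cG})=\lambda(\widetilde{\cF})-\lambda(f^*\!\wedge^2\!\cM)+\lambda(f^*T_X)=\lambda(\widetilde{\cF})-\tfrac32H^2-\tfrac52H\cdot\widetilde\omega.$$
Passing to the direct image on $S$ can only increase $\lambda$, since the higher direct image has finite length. The direct image of $\widetilde{\cF}$ has first Chern class $-3L-W$, and Proposition~\ref{prop-bog} applies to it. Combining this with \eqref{eq-H} and with Lemma~\ref{lem-kappa} for $\wS$, we obtain
\begin{equation}\label{eq-2}
\begin{split}
\kappa\ge{}&-2m_2-\delta+\Bigl(\frac34-\frac{2+e_2}{2d}\Bigr)x+\Bigl(\frac52+3p_2-\frac\zeta d\Bigr)y\\
&+p_2L\cdot W-3\sum_i v_{2,i}.
\end{split}
\end{equation}
Notice that $p_1>0>p_2$, so $L\cdot W$ has opposite signs in \eqref{eq-1} and \eqref{eq-2}.

Finally, on $\wS$ we have $\lambda(f^*\cM)=-\frac12H^2+\frac12H\cdot\widetilde\omega$. Proposition~\ref{prop-bog}, applied to the direct image of $f^*\cM$ on $S$, gives
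\begin{equation}\label{eq-3}
0\ge m_1+3m_2-\Bigl(\frac58+\frac{e_3}{2d}\Bigr)x+\Bigl(\frac12+2p_3\Bigr)y-2\sum_i v_{3,i}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop-main}]
Add \eqref{eq-1}, \eqref{eq-2} and \eqref{eq-3} with weights $9$, $11$ and $2$. The result is
\begin{equation}\label{eq-sum}
20\kappa\ge\frac{2d-\Gamma}{2d}\,x+R,\qquad\Gamma=40+9e_1+11e_2+2e_3,
\end{equation}
where
\begin{align*}
R&=9\gamma+2m_1-16m_2+(9p_1+11p_2)\,L\cdot W+\textstyle\sum_ig_i,\\
g_i&=\theta\,k_i(1-k_i/d)-20-\tfrac{27}2v_{1,i}-33v_{2,i}-4v_{3,i},\\
\theta&=20+\bigl(\tfrac{27}{2}\tau_1+33\tau_2+4\tau_3-11\zeta\bigr)/d.
\end{align*}

\begin{Claim}\label{claim-R}
We have $R\ge20\,\#\Delta$.
\end{Claim}

Recall that $\tau_1\ge\frac13$, and that $\tau_2=1$ and $\zeta=0$ when $4\mid d$. In all our degrees, therefore,
\begin{equation}\label{eq-root}
d(9p_1+11p_2)=\tfrac d2+9\tau_1+11\tau_2\ge18.
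\end{equation}
We next check that
\begin{equation}\label{eq-g}
g_i\ge20\ \text{ if }k_i\ge3,\qquad g_i\ge10\ \text{ if }k_i=2.
\end{equation}
If $3\le k_i\le d/2$, then $g_i\ge3\theta(1-3/d)-32.625$. If $k_i=2$, then $v_{2,i}\le2/d$, and so $g_i\ge2\theta(1-2/d)-24.375-66/d$. For $d\ge30$ we have $\theta>19.63$, and these two bounds exceed $20.3$ and $10.05$. For $d=24,28$ we have $\theta>21$, and they exceed $22$ and $11$. This proves \eqref{eq-g}.

Now $R$ is a sum of local contributions $R_b$ over the points $b\in B$. For $b\notin\Delta$ we have $R_b\ge0$. For $b\in\Delta$ there are five cases.
\begin{itemize}
\item If $b$ is mild and $\beta_b=0$, then Lemma~\ref{lem-mild} gives $R_b\ge9\cdot2+2=20$.
\item If $b$ is mild and $\beta_b=1$, there is exactly one base point of multiplicity $2$ over $b$. Lemma~\ref{lem-mild} gives $R_b\ge9\cdot4-16=20$.
\item If $\beta_b\ge2$, then over $b$ we have blown up either a point of multiplicity at least $3$ or two points of multiplicity $2$. So $R_b\ge20$ by \eqref{eq-g}.
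\item If $b$ is not mild and $\beta_b=1$, then $W$ contains the strict transform of $P_b$, which has $L$-degree $d-2$. So $R_b\ge10+18(d-2)/d\ge20$ by \eqref{eq-root} and \eqref{eq-g}.
\item If $b$ is not mild and $\beta_b=0$, then $W$ contains $P_b$, which has $L$-degree $d$. So $R_b\ge2+18=20$ by \eqref{eq-root}.
\end{itemize}
This proves Claim~\ref{claim-R}.

It remains to compare $\Gamma$ with $2d$. We always have $\Gamma\le73$, so $2d-\Gamma\ge1$ for $d\ge37$. The same holds in the remaining degrees:
$$
\begin{array}{c|cccccccc}
d&24&28&30&32&33&34&35&36\\ \hline
\Gamma&40&55&52&52&58&67&69&40
\end{array}
$$
Thus \eqref{eq-sum} and Claim~\ref{claim-R} give $20\,K_Y\cdot B\ge x/2d$. Since $x\ge H^2$, the proposition follows.
\end{proof}

\subsection{The Kodaira dimension}

\begin{proof}[Proof of Theorem~\ref{mainthm}(1)]
Let $Y_0$ be a smooth projective model of $\Hdg{d}{0}(X)$ with a morphism to the Chow variety. Let $D$ be the class of the divisor of curves meeting a general plane. It is the pullback of an ample class on the Chow variety, so it is nef and big. On any normal projective model $Y$, and for $B$ as above, we have $D\cdot B=H^2$. Here intersections are computed on a common resolution.

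Fix an ample divisor $A$ on $Y_0$, and let $\epsilon>0$ be a rational number such that $K_{Y_0}+\epsilon A$ is big. Choose an effective $\Theta\sim_{\mathbb Q}\epsilon A$ with $(Y_0,\Theta)$ klt. By \cite[Theorem 1.2]{BCHM} this pair has a log canonical model $Y$. The variety $Y$ is normal and projective, the divisor $N=K_Y+\Theta_Y$ is ample, and $N^{2d}=\vol(K_{Y_0}+\epsilon A)$.

Apply Proposition~\ref{prop-main} to a very ample multiple of $N$, and then use the Khovanskii--Teissier inequality:
$$N^{2d}\ge K_Y\cdot N^{2d-1}\ge\frac{D\cdot N^{2d-1}}{40d}\ge\frac{(D^{2d})^{1/2d}\,(N^{2d})^{1-1/2d}}{40d}.$$
So for rational $\epsilon>0$, the volume of $K_{Y_0}+\epsilon A$ is either zero or at least $D^{2d}/(40d)^{2d}$. This volume is continuous in $\epsilon$ and positive for large $\epsilon$. Therefore
$$\vol(K_{Y_0})\ge D^{2d}/(40d)^{2d}>0,$$
and $Y_0$ is of general type.

Any subvariety through a very general point of $Y_0$ is then also of general type. This applies to the general fiber of $u_{d,0}$, which is irreducible of dimension $2d-5$ by \cite{HRS}.
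\end{proof}

\begin{rem}\label{rem-eight}
The following is a heuristic and is not used above. Suppose that $B$ avoids the singularities of the Kontsevich space, and that its curves degenerate only by breaking off a single line. Take $S=P$. The formula of \cite{dJS2} then reads $K\cdot B=(2-1/d)x-3m_1$. For $4\mid d$, inequality \eqref{eq-3} gives $m_1\le\frac58x$, so that
$$K\cdot B\ge\Bigl(\frac18-\frac1d\Bigr)x.$$
This suggests that $\Hdg{d}{0}(X)$ stops being uniruled at $d=8$, immediately after the range of Theorem~\ref{mainthm}(2). A proof along our lines would need finer control of the divisor $W$, and better estimates in the degrees where $\cM|_C$ is not semistable.
\end{rem}

\end{document}
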